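\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\nabla}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sL}{\mathcal{L}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{defn}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\title{A finiteness theorem for four-manifolds\\ with scalar curvature bounded in $L^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that on a noncollapsed four-manifold with Ricci curvature bounded below, the $L^2$ norm of the scalar curvature controls the $L^2$ norm of the full curvature tensor, locally and linearly. No upper Ricci bound, equation or topological hypothesis is needed. With a diameter bound this gives finitely many diffeomorphism types, which was known for bounded Ricci curvature and for K\"ahler surfaces. The proof adapts the Gauss-Bonnet with cutoff argument of Haslhofer and M\"uller, with harmonic vector fields in place of the soliton potential.
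\end{abstract}

\section{Introduction}

We first recall the classical finiteness theorems. Cheeger proved that bounds for the sectional curvature, the diameter and the volume leave only finitely many diffeomorphism types of closed $n$-manifolds \cite{Che70}. Anderson and Cheeger replaced the sectional curvature bound by a two-sided Ricci bound and a bound for the energy $\int|\Rm|^{n/2}$ \cite{AC91}. In dimension four, Cheeger and Naber showed that the energy bound follows from the other assumptions \cite{CN15}. Their upper Ricci bound cannot simply be dropped: Perelman constructed four-manifolds with positive Ricci curvature, bounded diameter, volume bounded below and arbitrarily large second Betti number \cite{Per97}.

This raises the question of how much of the upper bound is needed. When the Ricci curvature is bounded below, its size is governed by the scalar curvature $R$, and the scale invariant measure of that size in dimension four is $\int R^2$. \emph{Does the Cheeger-Naber theorem hold if the upper Ricci bound is replaced by a bound for $\int R^2$?} Jiang and Wei \cite{JW24} removed the upper Ricci bound from the Anderson-Cheeger theorem, keeping the energy bound as a hypothesis. They also proved that a bound for $\int R^2$ suffices on \emph{K\"ahler surfaces}. To our knowledge the Riemannian case has remained open.

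In this article we answer the question affirmatively for \emph{all Riemannian four-manifolds}, by a local estimate that is linear in $\int R^2$. The difficulty is that the exponent is critical. The Ricci curvature may concentrate on many scales, and even where its $L^2$ norm is small the usual estimates for the harmonic radius are unavailable.

Our starting point is an argument of Haslhofer and M\"uller for Ricci shrinkers \cite[Sec.~4]{HM11}. They turn an $L^2$ bound for $\Rc$ into one for $\Rm$ by applying the Chern-Gauss-Bonnet formula with a cutoff along the level sets of the soliton potential. The cubic boundary term is handled by partial integration, using an identity for the divergence of $\Rm$. We have neither a potential nor their bound for the Euler characteristic. Instead we use vector fields with $\D^*\D V=0$. A similar partial integration bounds the cubic term for such fields, and it also controls $|V|$ \emph{pointwise}, despite the critical exponent. This produces vector fields without zeros on almost conical necks of any length, so that no topological term appears in the formula.

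We can now state the two main theorems.

\begin{thm}\label{main1}
For every $v>0$ there is $C(v)<\infty$ with the following property. If $(M^4,g)$ is complete, $\Rc\geq-3$ and $\Vol B_1(p)\geq v$, then
\begin{equation}\label{mainest}
\int_{B_1(p)}|\Rm|^2\,dV\leq C(v)\Big(1+\int_{B_2(p)}R^2\,dV\Big).
\end{equation}
\end{thm}

For closed manifolds this has the following consequence.

\begin{thm}\label{main2}
The closed connected Riemannian four-manifolds with
\[
\Rc\geq-3,\qquad \Vol M\geq v>0,\qquad \diam M\leq D,\qquad \int_M R^2\,dV\leq\Lambda
\]
fall into finitely many diffeomorphism types. Moreover, they satisfy
\[
\int_M|\Rm|^2\,dV+\sum_k b_k(M;\RR)\leq C(v,D)(1+\Lambda).
\]
\end{thm}

\begin{rem}
The linear growth in \eqref{mainest} is optimal, since $R^2\leq6|\Rm|^2$. The Eguchi-Hanson metric shows that the additive constant is needed, and the Gibbons-Hawking metrics show that $C$ must depend on $v$. By scaling, a complete four-manifold with $\Rc\geq0$ and $\Vol B_r(p)\geq vr^4$ for all $r$ satisfies $\int_M|\Rm|^2\leq C(v)(1+\int_MR^2)$.
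\end{rem}

Several further ideas are borrowed. From \cite{CN15} we take the slicing theorem, the blowup along a good slice, and the use of volume monotonicity to count non-conical scales. Integrating characteristic forms over slices to exclude singularities goes back to Cheeger, Colding and Tian \cite{CCT02}. The pointwise control of $|V|$ is a gain in the spirit of Wente's lemma \cite{Wen69}. The linear dependence comes from a decomposition theorem of Grigor'yan, Netrusov and Yau \cite{GNY04}, which builds on work of Korevaar. In other directions, Jiang and Naber proved the $L^2$ curvature bound in all dimensions under two-sided Ricci bounds \cite{JN21}, and Ozuch recently showed that a complete Ricci-flat four-manifold has finite energy exactly when $b_2$ is finite \cite{Ozu26}.

The plan is as follows. Section \ref{SecProp} contains the estimate for harmonic vector fields and the facts about limit spaces that we use. In Section \ref{SecReg} we show that on a cone the energy can concentrate only at the vertex or together with the Ricci curvature. Section \ref{SecGB} carries out the Gauss-Bonnet argument on necks and proves both theorems. Two standard lemmas are proved in Appendix \ref{App}.

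\section{Some properties of noncollapsed four-manifolds}\label{SecProp}

Except in the final proofs of the two theorems, all manifolds are complete, connected, oriented and four-dimensional. We fix $v>0$, write $\Delta=\operatorname{tr}\D^2$ on all tensors, and put
\[
\sE(U)=\int_U|\Rm|^2\,dV,\qquad \sF(U)=\int_U|\Rc|^2\,dV.
\]
Both quantities are scale invariant. Every vector field $V$ satisfies
\begin{equation}\label{algebra}
|\Rm||V|\leq C\big(|\D^2V|+|\Rc||V|\big),
\end{equation}
compare Munteanu-Wang \cite{MW15}. Indeed, in an orthonormal basis with $e_4=V/|V|$, the Ricci identity bounds the components of $\Rm$ with an index $4$ by $2|\D^2V|/|V|$. The other components form a three-dimensional algebraic curvature tensor, which is determined by its contraction $R_{ab}-R_{a4b4}$.

Call a ball $B_r(y)$ \emph{admissible} if $\Rc\geq-r^{-2}$, $\Vol B_r(y)\geq vr^4$ and $\diam M\geq100r$. Then the Sobolev inequality
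\begin{equation}\label{sobolev}
\|\varphi\|_{L^4}\leq C\|\D\varphi\|_{L^2},\qquad\varphi\in H^1_0(B_{4r}(y)),
\end{equation}
holds with $C=C(v)$. The scale invariant Poincar\'e inequality and the mean value inequality for subharmonic functions also hold on balls in $B_{4r}(y)$, see \cite{Li12}.

\begin{lemma}[Potential estimate]\label{potential}
Let $B_1(y)$ be admissible, let $\Omega\subset B_4(y)$ be a smooth domain, and let $\varphi$ be Lipschitz with compact support in $\Omega$. The solution of $-\Delta w=\varphi^2$, $w|_{\partial\Omega}=0$, satisfies $0\leq w\leq C(v)\int|\D\varphi|^2$.
\end{lemma}

The proof is in Appendix \ref{App}. We call a vector field \emph{harmonic} if $\Delta V=0$. The next lemma is our basic estimate. Note that only the Ricci curvature enters $\eta$.

\begin{lemma}[Harmonic vector fields]\label{key}
There are $\eps_0=\eps_0(v)>0$ and $C=C(v)$ as follows. Let $B_r(y)$ be admissible with $\sE(B_{4r}(y))\leq\eps_0$, and let $V$ be a harmonic vector field on $B_{4r}(y)$ with $|V|\leq L$. Put
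\[
\eta=r^{-1}\|\D V\|_{L^2(B_{4r}(y))}+L\,\sF(B_{4r}(y))^{1/2}.
\]
Then
\[
\|\D^2V\|_{L^2(B_r(y))}+\|\D V\|_{L^4(B_r(y))}\leq C\eta,\qquad \osc_{B_r(y)}|V|^2\leq C\eta(L+\eta).
\]
\end{lemma}

\begin{proof}
Scale to $r=1$ and let $T=\D V$. When we commute $\Delta$ and $\D$, the only derivative of the curvature that occurs is its divergence, and by the second Bianchi identity this is a linear expression in $\D\Rc$. Hence
\[
\Delta T=\Rm*T+\D\Rc*V.
\]
Let $0\leq\phi\leq1$ be smooth, equal to $1$ on $B_2(y)$ and supported in $B_3(y)$, with $|\D\phi|\leq2$. We test the equation with $\phi^2T$ and integrate the derivative off the Ricci tensor. This gives
\[
\int|\D(\phi T)|^2\leq\int|\D\phi|^2|T|^2+C\int|\Rm||\phi T|^2+CL\int|\Rc|\big(|\phi T|+|\D(\phi T)|\big).
\]
By H\"older's and Kato's inequalities and \eqref{sobolev}, the middle term is at most $C\eps_0^{1/2}\int|\D(\phi T)|^2$. For small $\eps_0$ we absorb it, and Young's inequality yields
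\begin{equation}\label{secondder}
\int|\D(\phi T)|^2\leq C\eta^2.
\end{equation}
Together with \eqref{sobolev} this is the first claim.

For the second claim we use $\Delta|V|^2=2|T|^2$. Solve $-\Delta w=2|\phi T|^2$ with zero boundary values on a smooth domain between $B_3(y)$ and $B_4(y)$. Lemma \ref{potential} and \eqref{secondder} give $0\leq w\leq C\eta^2$. By the Poincar\'e inequality there is a constant $c$ with $\||V|^2-c\|_{L^2(B_2(y))}\leq CL\eta$. The function $|V|^2+w-c$ is therefore harmonic on $B_2(y)$ with $L^2$ norm at most $C\eta(L+\eta)$. The mean value inequality finishes the proof.
\end{proof}

Our harmonic fields arise as follows. Let $B_r(y)$ be admissible, let $\Omega\subset B_{4r}(y)$ be open with smooth boundary, and let $f\in C^\infty(\overline\Omega)$ have constant Laplacian and $|\D f|\leq L$. The \emph{harmonic replacement} of $\D f$ is the harmonic field $V$ on $\Omega$ with $V=\D f$ on $\partial\Omega$. The maximum principle gives $|V|\leq L$. Testing $\Delta(\D f-V)=\Rc(\D f)$ with $\D f-V$ gives
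\begin{equation}\label{replace}
r^{-2}\|V-\D f\|_{L^2(\Omega)}+r^{-1}\|\D V-\D^2f\|_{L^2(\Omega)}\leq CL\,\sF(\Omega)^{1/2}.
\end{equation}

We turn to limit spaces.

\begin{defn}[Controlled sequences]
A sequence $(M_i,g_i,x_i)$ is \emph{controlled} if there are $\ell_i\to\infty$ such that $\Rc\geq-\ell_i^{-2}$ and $\Vol B_r(y)\geq vr^4$ for all $y\in B_{\ell_i}(x_i)$ and $r\leq\ell_i$. It is \emph{almost Ricci-flat} if in addition $\sF(B_\ell(x_i))\to0$ for every $\ell$. We write $\sL$ for the class of pointed Gromov-Hausdorff limits of almost Ricci-flat sequences.
\end{defn}

In a controlled sequence, balls of bounded radius at bounded distance from $x_i$ are admissible for large $i$. Both properties in the definition persist if we move the basepoints a bounded distance and then scale the metrics up. Every controlled sequence subconverges. We use the following results of Cheeger and Colding \cite{CC96,CC97,Col97} about its limit $(X,x_\infty)$.

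\begin{enumerate}
\item[(F1)] The volume measures converge to the four-dimensional Hausdorff measure. The ratio of $\Vol B_r(y)$ to the Euclidean value is nonincreasing in $r$ and at most $1$. Its limit for $r\to0$ is the \emph{density} $\theta(y)$. If the ratio is constant, $X$ is a metric cone with vertex $y$, and if it is identically $1$, then $X=\RR^4$. Tangent cones and asymptotic cones are metric cones. The tangent cones of $X=\RR^k\times C(Y)$ at points outside $\RR^k\times\{o\}$, where $o$ is the vertex, have the form $\RR^{k+1}\times C(Y')$.
\item[(F2)] A harmonic map $u:B_r(y)\to\RR^k$ is \emph{$\eps$-splitting} if the operator norm of $du$ is at most $1+\eps$ and the averages of $|\langle\D u^a,\D u^b\rangle-\delta_{ab}|^2$ and $r^2|\D^2u^a|^2$ are less than $\eps^2$. If $X=\RR^k\times S$, then for each $\ell$ there are $o(1)$-splitting maps on $B_\ell(x_i)$ converging uniformly to the projection. Conversely, maps that vanish at $x_i$ and are $o(1)$-splitting on every $B_\ell(x_i)$ subconverge to the projection of such a splitting.
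\item[(F3)] There is $\theta_1<1$ such that, if $\theta(y)\geq\theta_1$, then along a subsequence there are continuous maps $\Psi_i$ from a fixed neighborhood of $y$ to $M_i$ with $\Psi_i(z)\to z$ uniformly.
\end{enumerate}

Fact (F3) comes from the Reifenberg theorem \cite[App.~1]{CC97}, see also \cite{CJN21}. For $y_i\to y$ and small $s$ it provides uniformly bi-H\"older charts $\Phi_i:B_s(y_i)\to\RR^4$ with $\Phi_i(y_i)=0$, whose images contain a fixed ball around $0$. They subconverge to a chart $\Phi$, and one takes $\Psi_i=\Phi_i^{-1}\circ\Phi$.

The next lemma is also essentially contained in \cite{CC96}. Appendix \ref{App} proves the version that we need.

\begin{lemma}[Potentials on cones]\label{cone}
Let a controlled sequence converge to a cone with vertex $x_\infty$, let $d=d(x_i,\cdot)$, and fix $\ell$. For large $i$ there are smooth, uniformly Lipschitz functions $h_i$ on $B_\ell(x_i)$ with $\Delta h_i=4$, such that $h_i-d^2/2\to0$ uniformly and in $H^1$, and $\D^2h_i-g_i\to0$ in $L^2$.
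\end{lemma}

Finally we quote the slicing theorem of \cite{CN15} in dimension four. It requires only a lower Ricci bound.

\begin{thm}[Slicing, Cheeger-Naber]\label{slicing}
For every $\eps>0$ there is $\delta>0$ as follows. Let $\Rc\geq-\delta$ and let $u:B_2(x)\to\RR^2$ be $\delta$-splitting with $u(x)=0$. Then there is a set $G\subset B_1(0)\cap u(B_1(x))$ with $|B_1(0)\setminus G|<\eps$ such that, for all $y\in B_1(x)\cap u^{-1}(G)$ and $r\leq1/4$, the map $Au:B_r(y)\to\RR^2$ is $\eps$-splitting for some $A\in GL(2,\RR)$.
\end{thm}

\section{Proof of regularity away from the vertex}\label{SecReg}

The goal of this section is Proposition \ref{conereg}. We first show that small energy disappears in the limit when a line splits off, and deduce an $\eps$-regularity lemma. We then combine a two-dimensional Gauss-Bonnet argument with the slicing theorem to exclude singular cones that split off a line.

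\begin{defn}[Quiet points]
Let a controlled sequence converge to $X$, and let $y_i\to y\in X$. The point $y$ is \emph{quiet} if for some $s>0$ we have $\limsup_i\sE(B_s(y_i))<\eps_0$ and $\sF(B_s(y_i))\to0$.
\end{defn}

\begin{lemma}[Uniform convergence]\label{uniform}
Let $y$ be quiet and let $V_i$ be uniformly bounded harmonic fields on $B_{s_0}(y_i)$. Suppose that $\D V_i-c\,\mathrm{Id}\to0$ in $L^2$ for a constant $c$, and that $|V_i|^2-f_i\to0$ in $L^1$ for uniformly Lipschitz functions $f_i$. Then there is $s>0$ such that, on $B_s(y_i)$, we have $|V_i|^2-f_i\to0$ uniformly and $\D V_i$ is bounded in $L^4$. If $c=0$, then also $\D^2V_i\to0$ in $L^2(B_s(y_i))$.
\end{lemma}

\begin{proof}
Choose $s\leq s_0/5$ so that the definition of a quiet point holds with radius $5s$. For fixed $r\leq s$, Lemma \ref{key} applies to all balls $B_r(z)$ with $z\in B_s(y_i)$, with $\eta\leq C|c|r+o(1)$ uniformly in $z$. The choice $r=s$ gives the statements about derivatives. Moreover, the oscillation of $|V_i|^2-f_i$ on $B_r(z)$ is at most $C'r+o(1)$, with $C'$ independent of $r$, $z$ and $i$, while its average tends to zero. Let $i\to\infty$ and then $r\to0$.
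\end{proof}

\begin{lemma}[A line removes the energy]\label{line}
If $X$ splits off a line and $y\in X$ is quiet, then $\sE(B_s(y_i))\to0$ for some $s>0$.
\end{lemma}

\begin{proof}
Take splitting functions $u_i$ from (F2), and let $V_i$ be the harmonic replacement of $\D u_i$ on a smooth domain between $B_{s_0}(y_i)$ and $B_{2s_0}(y_i)$, with $s_0$ small. By \eqref{replace}, Lemma \ref{uniform} applies with $c=0$ and $f_i=1$. The claim follows from \eqref{algebra}.
\end{proof}

\begin{lemma}[$\eps$-regularity]\label{epsreg}
There is $\theta_0=\theta_0(v)<1$ as follows. Let a controlled sequence converge to $X$, let $y_i\to y$, and suppose that $\sF(B_s(y_i))\to0$ for some $s>0$. If $\theta(y)\geq\theta_0$, then $y$ is quiet.
\end{lemma}

\begin{proof}
We first claim that an almost Ricci-flat sequence converging to $\RR^4$ satisfies $\sE(B_\ell(x_i))\to0$ for all $\ell$. Consider the positive $1$-Lipschitz functions
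\[
\rho_i(z)=\sup\{r\leq1:\ \sE(B_r(z))\leq\eps_0/2\}.
\]
If they are uniformly bounded below on $\overline B_\ell(x_i)$, then all points of $\overline B_\ell(x_\infty)$ are quiet, and Lemma \ref{line} proves the claim.

Otherwise, let $z_i\in B_{\ell+1}(x_i)$ minimize $\rho_i(z)/(\ell+1-d(x_i,z))$. Along a subsequence the minimum tends to zero. Rescale distances by $\rho_i(z_i)^{-1}$ and use $z_i$ as basepoint. Before rescaling, the volume of $B_1(z_i)$ tends to the Euclidean value, so by Bishop-Gromov and (F1) the new limit is again $\RR^4$. By the choice of $z_i$, all rescaled balls of radius $1/2$ at bounded distance from $z_i$ have energy at most $\eps_0/2$ for large $i$. Thus every point of the new limit is quiet, and Lemma \ref{line} gives $\sE(B_2(z_i))\to0$ in the rescaled metrics. But this energy exceeds $\eps_0/2$. The claim is proved.

If the lemma were false, there would be a sequence of limits with non-quiet points $y^k$ as in the statement and $\theta(y^k)\to1$. Choose $s_k>0$ so small that $B_{ks_k}(y^k)$ lies in the region where $\sF\to0$ and has volume ratio at least $\theta(y^k)-1/k$. There are arbitrarily large $i$ with $\sE(B_{s_k}(y^k_i))\geq\eps_0/2$. Choosing such an $i=i(k)$ large enough and rescaling by $s_k^{-1}$ gives an almost Ricci-flat sequence that converges to $\RR^4$ and contradicts the claim.
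\end{proof}

\begin{lemma}[Gauss-Bonnet on slices]\label{integral}
Let an almost Ricci-flat sequence converge to $X=\RR\times C(Y)$, with $x_\infty=(0,o)$. If every point outside $\RR\times\{o\}$ is quiet, then $X=\RR^4$.
\end{lemma}

\begin{proof}
We will show that $\theta=\theta(x_\infty)\in(0,1]$ is an integer. Let $t$ be the coordinate on $\RR$ and let $\varrho$ be the distance from $\RR\times\{o\}$. The measure on $X$ is translation invariant and homogeneous of degree four, so its image under $(t,\varrho)$ is $4\pi\theta\varrho^2\,dt\,d\varrho$.

We omit the index $i$. On $B_7(x_i)$ take functions $u\to t$ from (F2) and $h\to(t^2+\varrho^2)/2$ from Lemma \ref{cone}. Then $q=2h-u^2\to\varrho^2$ uniformly. The gradient of $\langle\D u,\D h\rangle-u$ tends to zero in $L^2$, so by the Poincar\'e inequality this function is $L^2$-close to a constant. Its average on $B_s(x_i)$ is at most $2s+o(1)$ in absolute value, for every $s>0$. Hence it tends to zero in $L^2$.

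Let $V$ and $W$ be the harmonic replacements of $\D u$ and $\D h$ on a smooth domain between $B_5(x_i)$ and $B_6(x_i)$. By \eqref{replace}, $\D V\to0$ and $\D W-\mathrm{Id}\to0$ in $L^2$. Put
\[
U=\{z\in B_5(x_i):\ |u|<1,\ 1<q<4\}.
\]
For large $i$ these sets lie in $B_3(x_i)$, and they accumulate only on a compact set of quiet points. Lemma \ref{line} gives $\sE(U)\to0$. Lemma \ref{uniform}, applied to $V$, $W$ and $V+W$, gives
\[
|V|^2-1\to0,\qquad\langle V,W\rangle-u\to0,\qquad|W|^2-2h\to0\qquad\text{uniformly on }U.
\]
Consequently $Z=W-\langle V,W\rangle V/|V|^2$ satisfies $|Z|^2-q\to0$ uniformly, and
\[
e_1=V/|V|,\qquad e_2=Z/|Z|
\]
are smooth orthonormal fields on \emph{all} of $U$. Let $E$ be their orthogonal complement, an oriented plane bundle with local positive orthonormal frame $e_3,e_4$, and let $\pi_E$ be the projection onto $E$. Differentiating, we find $\D Z=\mathrm{Id}-e^1\otimes e_1+o(1)$ in $L^2(U)$. It follows that
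\begin{equation}\label{frames}
\D e_1\to0,\qquad \D e_2-q^{-1/2}\pi_E\to0,\qquad du-e^1\to0,\qquad d\sqrt q-e^2\to0
\end{equation}
in $L^2(U)$. By the Gauss equation, the induced connection on $E$ has curvature form
\[
\omega=\langle\Rm(\cdot,\cdot)e_4,e_3\rangle+\sum_{a=1,2}\langle\D e_a,e_3\rangle\wedge\langle\D e_a,e_4\rangle .
\]
Thus $\omega-q^{-1}e^3\wedge e^4\to0$ in $L^1(U)$. Since $du$ and $d\sqrt q$ are uniformly bounded on $U$, \eqref{frames} and volume convergence yield
\begin{equation}\label{eulerint}
\int_Udu\wedge d\sqrt q\wedge\omega=\int_Uq^{-1}\,dV+o(1)\longrightarrow8\pi\theta.
\end{equation}

On the other hand, the map $(u,\sqrt q):U\to(-1,1)\times(1,2)$ is proper. Its regular fibers $\Sigma$ are homologous closed oriented surfaces with trivial normal bundle. Since $E|_\Sigma\oplus\RR^2\cong T\Sigma\oplus\RR^2$, the Euler number of $E|_\Sigma$ is congruent to $\chi(\Sigma)$ modulo two, and so it is even. Hence $\int_\Sigma\omega=4\pi n_i$ for an integer $n_i$ that does not depend on the fiber. Integrating over the rectangle shows that the left side of \eqref{eulerint} equals $8\pi n_i$. Therefore $\theta=1$, and $X=\RR^4$ by (F1).
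\end{proof}

\begin{prop}[Regularity away from the vertex]\label{conereg}
Let a controlled sequence converge to a cone with vertex $x_\infty$, and let $y_i\to y\neq x_\infty$. If $\sF(B_s(y_i))\to0$ for some $s>0$, then $y$ is quiet.
\end{prop}

\begin{proof}
By (F1) and a diagonal argument, a tangent cone at $y$ belongs to $\sL$ and has the form $\RR\times C(Y)$. By Lemma \ref{epsreg} it suffices to show that every such element of $\sL$ is $\RR^4$.

\medskip
Step 1 (Two lines): Suppose that an almost Ricci-flat sequence converges to $\RR^2\times C(Y)$, based at the vertex, and that the density there is $\theta<1$. Fix $\theta'$ with $\max\{\theta,\theta_0,\theta_1\}<\theta'<1$. Let $\mathcal V_i(r)$ be the volume of an $r$-ball in the simply connected space form with $\Rc=-\ell_i^{-2}$, and put
\[
\sigma_i(z)=\sup\{r\leq1:\ \Vol B_r(z)\geq\theta'\mathcal V_i(r)\}.
\]
For each $i$ this function has a positive lower bound on $B_1(x_i)$. By Bishop-Gromov the defining inequality holds for all $r\leq\sigma_i(z)$, with equality at $r=\sigma_i(z)$ if $\sigma_i(z)<1$. By volume convergence, $\sigma_i(z_i)\to0$ whenever $d(x_i,z_i)\to0$.

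Take $o(1)$-splitting maps $u_i:B_2(x_i)\to\RR^2$ with $u_i(x_i)=0$. Let $G_i$ be the sets from Theorem \ref{slicing}, with parameters $\eps_i\to0$. For fixed small $t$, the same theorem on $B_{2t}(x_i)$ shows that $u_i(B_t(x_i))\cap B_t(0)$ has measure at least $t^2$ for large $i$, so it meets $G_i$. We can therefore choose $a_i\in G_i$ such that the slices $\Sigma_i=u_i^{-1}(a_i)\cap B_1(x_i)$ satisfy $d(x_i,\Sigma_i)\to0$.

Pick $z_i\in\Sigma_i$ at which $\sigma_i(z)/(1-d(x_i,z))$ is at most twice its infimum over $\Sigma_i$. This infimum tends to zero. Put $r_i=\sigma_i(z_i)$. For every $\ell$ and all large $i$ we then have
\begin{equation}\label{picked}
B_{\ell r_i}(z_i)\subset B_1(x_i),\qquad\sigma_i\geq r_i/3\quad\text{on }\Sigma_i\cap B_{\ell r_i}(z_i).
\end{equation}
A subsequence of $(M_i,r_i^{-2}g_i,z_i)$ converges to some $(X',z_\infty)\in\sL$. The ball $B_1(z_\infty)$ has volume ratio $\theta'$, so $X'\neq\RR^4$.

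Choose $k_i\to\infty$ with $k_ir_i\to0$ and $k_i^2\eps_i\to0$, and let $A_i$ be the matrix from Theorem \ref{slicing} for $B_{k_ir_i}(z_i)$. In the rescaled metrics, the maps $w_i=r_i^{-1}A_i(u_i-a_i)$ are $o(1)$-splitting on every $B_\ell(z_i)$. By (F2) we may assume that $X'=\RR^2\times S$ and that $w_i$ converges to the projection. We may also assume that $\Sigma_i$ converges locally in the Hausdorff sense to a closed set $\Sigma_\infty\subset\{0\}\times S$ containing $z_\infty$. By \eqref{picked}, the density is at least $\theta'$ on $\Sigma_\infty$.

We claim that $\Sigma_\infty$ is open in $\{0\}\times S$. Let $(0,b)\in\Sigma_\infty$, and take the maps $\Psi_i$ from (F3) near this point. For $b'$ close to $b$, the continuous maps $\xi\mapsto w_i(\Psi_i(\xi,b'))$ converge uniformly to the identity on a small closed disc around $0\in\RR^2$. By Brouwer's theorem they have zeros $\xi_i\to0$. Then $\Psi_i(\xi_i,b')\in\Sigma_i$, and hence $(0,b')\in\Sigma_\infty$.

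Since $S$ is connected, $\Sigma_\infty=\{0\}\times S$. By translation invariance all points of $X'$ have density at least $\theta'$, so they are quiet by Lemma \ref{epsreg}. By Lemma \ref{line}, the energy of the rescaled sequence tends to zero on every ball $B_\ell(z_i)$. As the energy is scale invariant, a diagonal argument exhibits any asymptotic cone of $X'$ as the limit of an almost Ricci-flat sequence with the same property. This cone splits off a line, so it is $\RR^4$ by Lemma \ref{integral}. Then $X'=\RR^4$ by (F1), a contradiction.

\medskip
Step 2 (One line): Let $X=\RR\times C(Y)\in\sL$. Its tangent cones outside $\RR\times\{o\}$ belong to $\sL$ and split off $\RR^2$, so they are Euclidean by Step 1. These points are quiet by Lemma \ref{epsreg}, and Lemma \ref{integral} gives $X=\RR^4$.
\end{proof}

\section{A Chern-Gauss-Bonnet argument on necks}\label{SecGB}

We now prove the main theorems. After estimating the energy of a neck, we first treat the case of small Ricci energy (Proposition \ref{small}) and then remove the smallness. Until the final proofs we assume
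\begin{equation}\label{standing}
\Rc\geq-3,\qquad\Vol B_r(y)\geq vr^4\quad\text{for }y\in B_3(p),\ r\leq1.
\end{equation}
Write $A_{s,t}(x)=\{s<d(x,\cdot)<t\}$. Let $\Theta(x,r)\in(0,1]$ be the ratio of $\Vol B_r(x)$ to the volume of a hyperbolic $r$-ball. It is nonincreasing in $r$.

\begin{defn}[Conical scales]
Let $x\in B_2(p)$ and $0<\delta\leq1/100$. A scale $r\in(0,\delta]$ is \emph{$\delta$-conical at $x$} if
\begin{equation}\label{conical}
\Theta(x,\delta r)-\Theta(x,r/\delta)\leq\delta\qquad\text{and}\qquad\sF(A_{r/8,8r}(x))\leq\delta.
\end{equation}
\end{defn}

\begin{lemma}[Radial fields]\label{radial}
For every $\tau>0$ there are $\delta>0$ and $K<\infty$, depending only on $v$ and $\tau$, as follows. If $r$ is $\delta$-conical at $x$, then $A=A_{r/5,5r}(x)$ carries a harmonic field $W$ such that, with $d=d(x,\cdot)$,
\[
|W|\geq d/2,\qquad\int_A|W-d\,\D d|^2\leq\tau^2r^6,\qquad\int_A\big(|\Rm|^2+r^{-4}|\D W|^4\big)\leq K.
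\]
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $\delta_i\to0$ and $K_i\to\infty$. Rescaled to $r=1$, they form a controlled sequence. By (F1) a subsequence converges to a cone with vertex $x_\infty$. By Proposition \ref{conereg}, all points of $A_{1/8,8}(x_\infty)$ are quiet.

Take $h_i$ from Lemma \ref{cone} with $\ell=9$. Let $W_i$ be the harmonic replacement of $\D h_i$ on a smoothly bounded open set between $A_{1/7,7}(x_i)$ and $A_{1/8,8}(x_i)$. By \eqref{replace}, $W_i-d\,\D d\to0$ and $\D W_i-\mathrm{Id}\to0$ in $L^2$. Cover the compact set $\{1/5\leq d\leq5\}$ in the limit by finitely many of the balls from Lemma \ref{uniform}. We find that on $A_{1/5,5}(x_i)$ the energy and $\|\D W_i\|_{L^4}$ stay bounded, and that $|W_i|^2-d^2\to0$ uniformly. So all three conclusions hold for large $i$, a contradiction.
\end{proof}

We use the Gauss-Bonnet theorem in Chern's original form \cite{Che44}: a smooth unit vector field $e$ determines a $3$-form $\Pi$ on its domain with
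\begin{equation}\label{chern}
\big(|\Rm|^2-4|\Rc|^2+R^2\big)dV=d\Pi,\qquad|\Pi|\leq C\big(|\Rm||\D e|+|\D e|^3\big).
\end{equation}
The point of the next estimate is that it does not depend on the length $m$ of the neck.

\begin{prop}[Energy of a neck]\label{neck}
There are $\delta=\delta(v)>0$ and $C=C(v)$ as follows. If the scales $r_j=2^{-j}r_0$, $0\leq j\leq m$, are all $\delta$-conical at $x$, then $N=\{r_m\leq d(x,\cdot)\leq r_0\}$ satisfies
\[
\sE(N)\leq C+4\sF(N).
\]
\end{prop}

\begin{proof}
Let $W_j$ be the field from Lemma \ref{radial} at scale $r_j$. Choose a smooth function $\tilde d$ on $M\setminus\{x\}$ with $|\tilde d-d|\leq d/100$ and $|\D\tilde d|\leq2$, and put $S_j=\{r_{j+1}\leq\tilde d\leq r_j\}$ for $0\leq j<m$. The function $|W_j-W_{j+1}|^2$ is subharmonic. The mean value inequality on balls of radius $r_j/10$ gives $|W_j-W_{j+1}|\leq C(v)\tau r_j$ on $S_j$. We fix $\tau=\tau(v)$ so that this is at most $d/4$. This also fixes $\delta$ and $K$. For $m\leq1$ the claim is contained in Lemma \ref{radial}, so let $m\geq2$.

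Take a smooth $\psi\geq0$ supported in $(1/2,2)$ with $\sum_{j\in\ZZ}\psi(2^jt)=1$ for $t>0$, and let $\psi_j=\psi(\tilde d/r_j)$. On $S_j$ the smooth field $W=\sum_{k=0}^m\psi_kW_k$ is a convex combination of $W_j$ and $W_{j+1}$, and
\[
|W|\geq d/4,\qquad|\D W|\leq|\D W_j|+|\D W_{j+1}|+C.
\]
Hence $e=W/|W|$ is defined on all of $\{r_m\leq\tilde d\leq r_0\}$, and $\int_{S_j}|\D e|^4\leq C$ for every $j$.

The cutoff function $\vartheta=\sum_{j=1}^{m-1}\psi_j$ has compact support in $\{r_m<\tilde d<r_0\}$ and equals $1$ on $\{r_{m-1}\leq\tilde d\leq r_1\}$. Its gradient is supported in $S=S_0\cup S_{m-1}$, and $\|\D\vartheta\|_{L^4}\leq C$. By \eqref{chern}, Stokes' theorem and H\"older's inequality,
\begin{align*}
\int\vartheta\big(|\Rm|^2-4|\Rc|^2\big)dV&\leq-\int d\vartheta\wedge\Pi\\
&\leq C\|\D\vartheta\|_{L^4}\Big(\|\Rm\|_{L^2(S)}\|\D e\|_{L^4(S)}+\|\D e\|_{L^4(S)}^3\Big)\leq C.
\end{align*}
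Finally, $\vartheta$ agrees with the indicator function of $N$ outside the two annuli of Lemma \ref{radial} at the scales $r_0$ and $r_m$. Each of these has energy at most $K$, and the claim follows.
\end{proof}

\emph{For the rest of the section $\delta$ is fixed, ``conical'' means $\delta$-conical, and constants depend only on $v$ unless indicated otherwise.}

For $r_j=2^{-j}r_0$ with $r_0\leq\delta$, the intervals $[\delta r_j,r_j/\delta]$ overlap at most $1+2\log_2(1/\delta)$ times. Since $\Theta$ is monotone, there is $m_0=m_0(v)$ such that at each point
\begin{equation}\label{count}
\text{the first condition in \eqref{conical} fails for at most $m_0$ of the scales $r_j$, $j\geq0$.}
\end{equation}

\begin{prop}[Small Ricci energy]\label{small}
If $y\in B_1(p)$, $r\leq\delta$ and $\sF(B_{12r}(y))\leq\delta$, then $\sE(B_r(y))\leq C$.
\end{prop}

\begin{proof}
We follow the energy down to a point. Let $r_j=2^{-j}r$ and $y_0=y$. Inductively, let $y_{j+1}$ maximize $z\mapsto\sE(B_{r_{j+1}}(z))$ on $\overline B_{2r_j}(y_j)$. Put $a_j=\sE(B_{r_j}(y_j))$. By covering, $a_j\leq C_0a_{j+1}$ for a universal $C_0\geq1$. The points $y_j$ converge to a point $x$ with $d(x,y_j)\leq4r_j$, and $a_j\to0$ because the metric is smooth. The second condition in \eqref{conical} holds at $x$ for every $r_j$, so all but at most $m_0$ of these scales are conical at $x$.

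Suppose that $r_k,\dots,r_l$ are conical at $x$. By Proposition \ref{neck}, the neck $N=\{r_l\leq d(x,\cdot)\leq r_k\}$ has energy at most $C_1=C_1(v)$. We claim that
\begin{equation}\label{run}
a_k\leq C_0^3(a_l+2C_1).
\end{equation}
This is clear if $l\leq k+3$ or $a_{k+3}\leq2C_1$, so assume neither. For $j\geq k+3$ we have $B_{r_j}(y_j)\subset B_{r_k}(x)$. In particular
\[
b:=\sE(B_{r_l}(x))\geq a_{k+3}-C_1>C_1.
\]
If $k+3\leq j<l$ and $a_j>C_1$, then $B_{r_j}(y_j)$ is not contained in $N$, so it meets $B_{r_l}(x)$. Thus $d(x,y_j)\leq2r_j$, and $x$ was a competitor in the choice of $y_{j+1}$. This gives $a_{j+1}\geq b>C_1$. By induction $a_l\geq b\geq a_{k+3}-C_1$, which proves \eqref{run}.

For any $J$, we can pass from $a_0$ to $a_J$ by using \eqref{run} at most $m_0+1$ times and the inequality $a_j\leq C_0a_{j+1}$ at most $2m_0$ times. Hence $a_0\leq C(1+a_J)$, and we let $J\to\infty$.
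\end{proof}

An \emph{annulus} is now a set $A=\{s\leq d(x,\cdot)<t\}$ with $0\leq s<t$, and we write $2A=\{s/2\leq d(x,\cdot)<2t\}$.

\begin{lemma}[Annuli of arbitrary modulus]\label{annuli}
There is $C_2=C_2(v)$ such that every annulus $A$ with $\sF(2A\cap B_2(p))\leq\delta$ satisfies $\sE(A\cap B_1(p))\leq C_2$.
\end{lemma}

\begin{proof}
Let $A'=A\cap B_1(p)$. For $y\in A'\setminus\{x\}$ and $r=\min\{\delta,d(x,y)/24\}$ we have $B_{12r}(y)\subset2A\cap B_2(p)$, so $\sE(B_r(y))\leq C$ by Proposition \ref{small}. Put $r_j=2^{-j}\delta$. By covering, the set $A'\setminus B_\delta(x)$ and each of the shells $A'\cap\{r_{j+1}\leq d(x,\cdot)\leq r_j\}$ have energy at most $C$.

We may thus assume that $B_\delta(x)$ meets $B_1(p)$, so that $B_{8\delta}(x)\subset B_2(p)$. By \eqref{count}, all but at most $m_0$ of the scales $r_j\in[4s,t/4]$ are conical at $x$. The conical ones form at most $m_0+1$ runs of consecutive scales. Each run spans a neck in $2A\cap B_2(p)$, whose energy is at most $C+4\delta$ by Proposition \ref{neck}. For an infinite run this follows by monotone convergence. At most $2m_0+8$ nonempty shells are not contained in these necks, and the lemma follows.
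\end{proof}

The last ingredient is \cite[Thm.~1.1]{GNY04}, which we state for compact spaces.

\begin{thm}[Grigor'yan-Netrusov-Yau]\label{gny}
Let $Z$ be a compact metric space in which every ball can be covered by $n_0$ balls of half the radius, and let $\nu$ be a finite nonatomic Borel measure on $Z$. For every positive integer $k$ there are annuli $A_1,\dots,A_k$ in $Z$ such that the sets $2A_j$ are disjoint and $\nu(A_j)\geq c\,\nu(Z)/k$, where $c=c(n_0)>0$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main1}]
Passing to the orientation cover does not decrease the volume or the energy of the unit ball, and it at most doubles $\int_{B_2}R^2$. So we may assume that $M$ is oriented. By Bishop-Gromov, \eqref{standing} holds after multiplying $v$ by a universal constant.

Apply Theorem \ref{gny} to $Z=\overline B_2(p)$ with the distance of $M$, where $n_0$ is universal by Bishop-Gromov. Take
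\[
\nu(U)=\sE(U\cap B_1(p)),\qquad k=\lfloor\sF(B_2(p))/\delta\rfloor+1.
\]
Since the doubled annuli are disjoint in $Z$, one of them satisfies $\sF(2A_j\cap B_2(p))\leq\delta$. Lemma \ref{annuli} gives $c\,\sE(B_1(p))/k\leq C_2$, that is,
\[
\sE(B_1(p))\leq C\big(1+\sF(B_2(p))\big).
\]
Finally, $\Rc+3g\geq0$ implies $|\Rc+3g|\leq R+12$, and $\Vol B_2(p)$ is universally bounded. This proves \eqref{mainest}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By Bishop-Gromov, $M$ is covered by $C(D)$ unit balls, each of volume at least $c(v,D)>0$. Theorem \ref{main1} then gives $\int_M|\Rm|^2\leq C(v,D)(1+\Lambda)$. The theorem of Jiang and Wei \cite{JW24} states that closed $n$-manifolds with $\Rc\geq-(n-1)$, volume bounded below, and diameter and $\int|\Rm|^{n/2}$ bounded above have finitely many diffeomorphism types. This proves the first claim.

For the Betti numbers we may pass to the orientation cover, which has diameter at most $4D$. Then $b_1=b_3\leq C(D)$ by the theorem of Gromov and Gallot, see \cite{Gro99}. Moreover $b_2=\chi-2+2b_1$, and $32\pi^2\chi\leq\int(|\Rm|^2+R^2)$ by Chern-Gauss-Bonnet.
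\end{proof}

\appendix
\section{Proofs of two lemmas from Section 2}\label{App}

\begin{proof}[Proof of Lemma \ref{potential}]
We use Maz'ya's truncation argument. Let $G\geq0$ be the Dirichlet Green function of $\Omega$ with pole $z$. Since $\int|\D\min\{G,t\}|^2=t$, inequality \eqref{sobolev} gives $\Vol\{G>t\}\leq Ct^{-2}$. Thus every measurable $E\subset\Omega$ satisfies
\begin{equation}\label{green}
\int_EG\,dV\leq\int_0^\infty\min\{\Vol E,Ct^{-2}\}\,dt\leq C(\Vol E)^{1/2}.
\end{equation}
For $k\in\ZZ$ let $E_k=\{|\varphi|>2^k\}$. Applying \eqref{sobolev} to $\min\{(|\varphi|-2^{k-1})_+,2^{k-1}\}$ gives
\[
4^k(\Vol E_k)^{1/2}\leq C\int_{E_{k-1}\setminus E_k}|\D\varphi|^2.
\]
Therefore $w(z)=\int G\varphi^2\leq\sum_k4^{k+1}\int_{E_k}G\leq C\int|\D\varphi|^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{cone}]
Scale to $\ell=1$, write $B_s=B_s(x_i)$, and let $f=d^2/2$. Laplacian comparison gives $\Delta f\leq4+o(1)$ on $B_5$ in the sense of measures. For $\zeta=(25/2-f)_+$ we have
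\[
\int\zeta\,(4-\Delta f)=\int_{B_5}(50-3d^2)\,dV\longrightarrow0,
\]
because the last integral vanishes on a four-dimensional cone. Hence the total variation of $\Delta f-4$ on $B_4$ tends to zero.

On a smooth domain $\Omega$ between $B_3$ and $B_4$, solve $\Delta h=4$ with $h=f$ on $\partial\Omega$. By the maximum principle and \eqref{green}, $h$ is uniformly bounded. So
\[
\int_\Omega|\D(h-f)|^2=\int_\Omega(h-f)(\Delta f-4)\longrightarrow0,
\]
and $h-f\to0$ in $H^1$. The Cheng-Yau gradient estimate for the harmonic function $h-2t^2$ on $\Omega\times\RR$ bounds $|\D h|$ on $B_{5/2}$. In particular $h-f\to0$ uniformly on $B_2$, and $|\D h|^2-2h\to0$ in $L^1(B_2)$. Bochner's formula reads
\[
\tfrac12\Delta\big(|\D h|^2-2h\big)=|\D^2h-g|^2+\Rc(\D h,\D h).
\]
We integrate it against a cutoff function from \cite{CC96} that equals $1$ on $B_1$, is supported in $B_2$ and has uniformly bounded Laplacian. Since $\Rc\geq-o(1)$, we obtain $\int_{B_1}|\D^2h-g|^2\to0$.
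\end{proof}

\begin{thebibliography}{GNY04}
\small
\bibitem[AC91]{AC91} M. Anderson and J. Cheeger, Diffeomorphism finiteness for manifolds with Ricci curvature and $L^{n/2}$-norm of curvature bounded, \emph{Geom. Funct. Anal.} 1 (1991).
\bibitem[Che70]{Che70} J. Cheeger, Finiteness theorems for Riemannian manifolds, \emph{Amer. J. Math.} 92 (1970).
\bibitem[CC96]{CC96} J. Cheeger and T. Colding, Lower bounds on Ricci curvature and the almost rigidity of warped products, \emph{Ann. of Math.} 144 (1996).
\bibitem[CC97]{CC97} J. Cheeger and T. Colding, On the structure of spaces with Ricci curvature bounded below I, \emph{J. Differential Geom.} 46 (1997).
\bibitem[CCT02]{CCT02} J. Cheeger, T. Colding and G. Tian, On the singularities of spaces with bounded Ricci curvature, \emph{Geom. Funct. Anal.} 12 (2002).
\bibitem[CJN21]{CJN21} J. Cheeger, W. Jiang and A. Naber, Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below, \emph{Ann. of Math.} 193 (2021).
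\bibitem[CN15]{CN15} J. Cheeger and A. Naber, Regularity of Einstein manifolds and the codimension 4 conjecture, \emph{Ann. of Math.} 182 (2015).
\bibitem[Che44]{Che44} S.-S. Chern, A simple intrinsic proof of the Gauss-Bonnet formula for closed Riemannian manifolds, \emph{Ann. of Math.} 45 (1944).
\bibitem[Col97]{Col97} T. Colding, Ricci curvature and volume convergence, \emph{Ann. of Math.} 145 (1997).
\bibitem[GNY04]{GNY04} A. Grigor'yan, Y. Netrusov and S.-T. Yau, Eigenvalues of elliptic operators and geometric applications, \emph{Surveys in Differential Geometry} IX, International Press, 2004.
\bibitem[Gro99]{Gro99} M. Gromov, \emph{Metric structures for Riemannian and non-Riemannian spaces}, Birkh\"auser, 1999.
\bibitem[HM11]{HM11} R. Haslhofer and R. M\"uller, A compactness theorem for complete Ricci shrinkers, \emph{Geom. Funct. Anal.} 21 (2011).
\bibitem[JN21]{JN21} W. Jiang and A. Naber, $L^2$ curvature bounds on manifolds with bounded Ricci curvature, \emph{Ann. of Math.} 193 (2021).
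\bibitem[JW24]{JW24} W. Jiang and G. Wei, Finite diffeomorphism theorem for manifolds with lower Ricci curvature and bounded energy, arXiv:2405.07390.
\bibitem[Li12]{Li12} P. Li, \emph{Geometric analysis}, Cambridge University Press, 2012.
\bibitem[MW15]{MW15} O. Munteanu and J. Wang, Geometry of shrinking Ricci solitons, \emph{Compos. Math.} 151 (2015).
\bibitem[Ozu26]{Ozu26} T. Ozuch, Energy and topology of Ricci-flat 4-manifolds, arXiv:2611.33132.
\bibitem[Per97]{Per97} G. Perelman, Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers, in \emph{Comparison geometry}, MSRI Publ. 30, 1997.
\bibitem[Wen69]{Wen69} H. Wente, An existence theorem for surfaces of constant mean curvature, \emph{J. Math. Anal. Appl.} 26 (1969).
\end{thebibliography}
\end{document}
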